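# Strict concavity and differentiability of the shape function for planar last-passage percolation and directed polymers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider last-passage percolation and the directed polymer on $\mathbb Z^2$ with arbitrary nonconstant i.i.d. weights having a moment of order greater than two. We prove that at every temperature, zero included, the shape function is differentiable in the open quadrant and has no linear segment other than the Durrett–Liggett percolation cone at zero temperature. This verifies the regularity hypotheses in the theory of Busemann functions and geodesics of Georgiou, Rassoul-Agha and Seppäläinen, under their original assumptions.

## 1. Introduction

Let $(\omega_x)_{x\in\mathbb Z^2}$ be i.i.d. real random variables. We assume throughout that

$$\omega_0\text{ is not a.s. constant, and }\ \mathbb E|\omega_0|^\alpha<\infty\ \text{ for some }\alpha>2. \tag{H}$$

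Fix $\beta\in(0,\infty]$, with $\beta^{-1}=0$ if $\beta=\infty$. The weight $\omega(\pi)$ of an up-right path is the sum of the weights of its vertices, the last one omitted. For a finite nonempty set $\Pi$ of paths, put

$$G(\Pi)=\beta^{-1}\log\sum_{\pi\in\Pi}e^{\beta\omega(\pi)}\quad(\beta<\infty),\qquad G(\Pi)=\max_{\pi\in\Pi}\omega(\pi)\quad(\beta=\infty).$$

Write $G(x,z)$ when $\Pi$ consists of all paths from $x$ to $z$. The case $\beta=\infty$ is the corner growth model, and $\beta<\infty$ is the directed polymer.

By the shape theorem ([14], [17], [9, §2]), there is a deterministic, continuous, concave, symmetric, 1-homogeneous function $g$ on $\mathbb R_+^2$ such that

$$\max_{x\in\mathbb Z_+^2,\ |x|_1=n}|G(0,x)-g(x)|=o(n)\quad\text{a.s.} \tag{1.1}$$

By superadditivity, $\mathbb EG(0,x)\le g(x)=\lim_N \mathbb EG(0,Nx)/N$.

Let $\gamma(v)=g(v,1-v)$ for $v\in[0,1]$, and let $M=\operatorname{ess\,sup}\omega_0$. Define

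$$\mathcal P=\{v:\gamma(v)=M\}\quad(\beta=\infty),\qquad \mathcal P=\emptyset\quad(\beta<\infty).$$

The set $\mathcal P$ is an interval, possibly empty. It has more than one point exactly when $\beta=\infty$ and $\mathbb P(\omega_0=M)$ exceeds the critical probability $\vec p_c$ of oriented site percolation. It is then the *percolation cone* ([6], [13]; see [10, §2.3] for this model).

**Theorem.** *Assume* (H) *and let $\beta\in(0,\infty]$.*

*(a) Every nondegenerate interval on which $\gamma$ is affine is contained in $\mathcal P$. In particular, $\gamma$ is strictly concave unless $\beta=\infty$ and $\mathbb P(\omega_0=M)>\vec p_c$.*

*(b) $\gamma$ is differentiable on $(0,1)$.*

Atoms are allowed. The upper-tail condition is nearly optimal, since $g$ is infinite in the open quadrant when $\mathbb E(\omega_0^+)^2=\infty$ [14].

### Previous results and what is new

The function $g$ is explicit for exponential and geometric weights at $\beta=\infty$ ([18]; see [7]) and for the log-gamma polymer [19]. Differentiability at the edge of the percolation cone goes back to Auffinger and Damron [2]. Bakhtin and Dow [4] proved differentiability for polymers in continuous space, using a shear invariance that the lattice lacks.

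In 2026, OpenAI [16] proved strict convexity of the limit shape of undirected first-passage percolation with exponential weights, and differentiability for Gamma weights. Later improvements of these first-passage results are reported in [11, §1.4]. Janjigian, Rassoul-Agha and Seppäläinen [10] adapted [16] to prove (b) for $\beta=\infty$, assuming more than four moments of $\omega_0^+$ and more than one of $\omega_0^-$. They expect that more than two moments of $\omega_0^+$ suffice. They also announce a forthcoming adaptation of [16] to strict concavity at $\beta=\infty$ ([10, §1.5], [11, Remark 3.3]). To my knowledge that proof has not appeared.

The new results are:

- both (a) and (b) at every positive temperature, which to my knowledge were open outside the solvable case;
- a proof of (a) at zero temperature for every law satisfying (H), which answers the directed form of the question on flat edges in [3, §2.5];
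- (b) at zero temperature with $2+\varepsilon$ moments in place of $4+\varepsilon$.

The proofs use no result from [10, 11, 16]. They do not give a curvature bound.

**Corollary.** *Assume* (H). *If $\beta=\infty$, assume also that $\omega_0$ is bounded below, as in* [7, 8].

1. *For each $v\in(0,1)$, almost surely the Busemann limit $\lim_n[G(x,z_n)-G(y,z_n)]$ exists for all $x,y$, and it is the same for all sequences with $z_n/n\to(v,1-v)$.*
2. *If $\beta=\infty$, then almost surely every semi-infinite geodesic either has an asymptotic direction or has all its limiting directions in $\mathcal P$.*
3. *The $\cdot/GI/1$ queue with service time $\omega_0\ge0$ has an ergodic fixed point of every mean greater than $\mathbb E\omega_0$. (In* [12] *this was obtained for an unidentified closed set of means.)*
4. *Let $\beta<\infty$ and $h\in\mathbb R$. Almost surely, under the Gibbs measure on $n$-step paths from $0$ with weights $e^{\beta(\omega(\pi)+h\,\pi_n\cdot e_1)}$, the velocity $\pi_n/n$ converges in probability to a deterministic limit.*

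*Proof.* Statement 1 is known to hold if $\gamma$ is differentiable on $(0,1)$ ([7, Corollary 6.2], [9, §3]). By [8, Theorem 2.1] and (b), the limiting directions of a semi-infinite geodesic lie in one interval on which $\gamma$ is affine, so (a) gives 2. By [7, Lemma 7.6(b)], each value of $\frac{d}{ds}g(s,1)$ is the mean of an ergodic fixed point. By (b) and [7, Lemma 4.1], these values fill $(\mathbb E\omega_0,\infty)$, which gives 3. In 4, (1.1) shows that the velocity concentrates on the maximizers of $\gamma(v)+hv$, and by (a) there is only one. ∎

### Outline of the proof

Suppose $\gamma$ has a linear segment. Let $D(n)$ be the expected shortfall $g-G$ at distance $n$ in the interior directions of the segment.

1. Flatness lets us repair a path cheaply by *inserting new rows into the environment*. Together with an entropy coupling, this gives a speed limit for near-optimal paths.
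2. Optimal paths toward the ends of the segment travel at almost this limit, so they are thin. At length $n=2^j$ their width is $O(\delta_jn)$, where $\sum_{j\le J}\delta_j=o(\log J)$.
3. A grid of thin paths gives roughly $D(2n)\le(1+C\delta_j)D(n)$. Hence $D(2^j)=j^{o(1)}$.
4. Thin paths must fluctuate, so $D(2^j)\ge c\delta_j^{-1/2}$. This contradicts 2 and 3.

Paths near the two ends of a face, nonnegative cocycle defects and a perturbative lower bound also appear in [16]. Here row insertion and a summation over scales take the place of the contraction argument of that paper.

For (b) we follow the strategy of [16], and Lemma 4.1 is a variant of its estimate on rare fast crossings. The tail bound of Lemma 4.3 replaces its nested grids and its use of the BK inequality.

## 2. Tools

From now on a vertex $x$ is written as $(t,y)=(x_1+x_2,x_1)$. A step raises the *level* $t$ by 1 and raises $y$ by 0 or 1, and $g(t,y)=t\gamma(y/t)$. The vertex of a path $\pi$ on level $t$ is $\pi_t$. A path from level $t$ to level $t'$ has *duration* $t'-t$ and uses only weights in the *slab* of levels $[t,t')$.

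For $v\in[0,1]$ put
$$\langle n,v\rangle=(n,\lfloor nv\rfloor),\qquad \mathrm{Box}_v(m,w)=\{0\le t\le m,\ |y-vt|\le w\}.$$
The points $\langle n,v\rangle$, $n\ge0$, form a path. Along any path, $y-vt$ changes by at most 1 per step.

Constants $c,C$ may change from line to line. They may depend on the weight law, on $\beta$, and on the hypothetical segment or corner. Ties in random choices are broken by a fixed ordering.

A *bundle* is a nonempty set of paths with common first and last vertices. It *crosses* a box if its paths lie in the box and run from its lowest level to its highest. A *support* is a linear function $\ell$ with $\ell\ge g$ on $\{0\le y\le t\}$. Given a support, the *cost* of a bundle $\Pi$ from $x$ to $z$ is
$$T(\Pi)=\ell(z-x)-G(\Pi),\qquad\text{and}\qquad T(x,z)=\ell(z-x)-G(x,z).$$
Cost is additive under concatenation of bundles. Also $T(x,z)\le T(\Pi)$ and $\mathbb ET(x,z)\ge0$. Finally,

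$$\text{if $\Pi$ is a union of $k$ bundles, one of them has cost at most } T(\Pi)+\beta^{-1}\log k. \tag{2.1}$$

Reflecting the environment through a point gives the same model, except that the first vertex of a path is omitted instead of the last. This affects neither $g$, nor (1.1) (since $\omega_x=o(|x|)$ a.s.), nor any proof below. So every estimate has a time-reversed version.

### Counting and the rate of convergence

The first lemma is a greedy-path bound of the kind used in [14].

**Lemma 2.1.** *Let $A_0,\dots,A_{N-1}$ be independent random subsets of $\mathbb R$. Suppose each meets any given interval of length $\rho$ with probability at most $p$. Let $X$ be the maximum of $\#\{l:u_l\in A_l\}$ over real sequences with $u_0=0$ and $\sum|u_l-u_{l-1}|\le VN$. Then, with an absolute constant $C$,*
$$\mathbb EX\le CN\big(p+\sqrt{pV/\rho}\,\big).$$

*Proof.* If $X\ge k$, record $k$ successful indices $l$ and the integers $\lfloor u_l/\rho\rfloor$. Starting from 0, these integers have total variation at most $VN/\rho+k$. Hence
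$$\mathbb P(X\ge k)\le\binom Nk2^k\binom{\lfloor VN/\rho\rfloor+2k}{k}p^k\le\Big[\frac{2e^2pN}{k}\Big(2+\frac{VN}{\rho k}\Big)\Big]^k.$$
For $\mu=C'N(p+\sqrt{pV/\rho})$ with $C'$ large, this is at most $(\mu/k)^k$ when $k\ge\mu$. Summing over $k>2\mu$ gives $\mathbb EX\le4\mu$. ∎

Apply the lemma with $\rho=V=1$ and $A_l=\{y:|\omega_{(l,y)}|>u\}$, and integrate over $u>Q\ge1$. With the maximum taken over paths of duration $N$ from 0, we get

$$\mathbb E\max_\pi\sum_{l<N}(|\omega_{\pi_l}|-Q)^+\le CNQ^{1-\alpha/2}. \tag{2.2}$$

The next lemma is a crude bound of Alexander's type [1].

**Lemma 2.2.** *There is $\theta_0\in(0,1)$ such that $\mathbb E\max_{t(z)\le n}|G(0,z)-g(z)|\le Cn^{\theta_0}$.*

*Proof.* Clip the weights to $[-Q,Q]$ with $Q=n^{1/4}$. By (2.2), this changes the quantity to be estimated by at most $CnQ^{1-\alpha/2}$. So we may work with the clipped weights.

Changing one level changes $G$ by at most $2Q$. By the bounded differences inequality, $G(0,z)-\mathbb EG(0,z)$ is sub-Gaussian with variance proxy $Q^2t(z)$. Its maximal absolute value over $t(z)\le n$ therefore has mean at most $CQ\sqrt{n\log(n+1)}$.

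Fix $t\le n$ and let $f(y)=\mathbb EG(0,(t,y))$. Paths from $(0,0)$ to $(t,y+1)$ and from $(0,1)$ to $(t,y)$ must meet. Exchanging their tails at the first meeting is injective and preserves total weight. Hence $f(y+1)+f(y-1)\le2f(y)$.

Now let $z=(t,y)$. Classify paths from 0 to $Nz$ by their vertices $z_l$ on the levels $lt$. There are at most $(t+1)^N$ classes. For each class, $\sum_lG(z_l,z_{l+1})$ has mean at most $Nf(y)$, by concavity, and variance proxy $Q^2tN$. Thus
$$N^{-1}\mathbb EG(0,Nz)\le f(y)+Q\sqrt{2t\log(t+1)}+\beta^{-1}\log(t+1).$$
Letting $N\to\infty$ bounds the nonnegative quantity $g(z)-f(y)$. ∎

Fix $\theta\in(\theta_0,1)$ for the rest of the paper.

### From one long path to a typical box

Fix $v\in[0,1]$, integers $m,N\ge1$, and a vertex $z$ on level $Nm$ reachable from 0. Let $q=y-vt$. For a path from 0 to $z$, define:

- $z_l$, its vertex on level $lm$;
- $\Delta_l$, the maximum of $|q-q(z_l)|$ between $z_l$ and $z_{l+1}$;
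- $x_l$, the first vertex at which this maximum is attained.

Prescribing all $z_l$ and $x_l$ splits the paths into at most $(m+1)^{3N}$ classes. We call the cheapest class the *optimal decomposition*. It is a concatenation of bundles $\Pi_0,\dots,\Pi_{N-1}$ of duration $m$, and each $\Pi_l$ is a concatenation of two bundles meeting at $x_l$. By (2.1),

$$\sum_lT(\Pi_l)\le T(0,z)+3N\beta^{-1}\log(m+1). \tag{2.3}$$

**Lemma 2.3.** *Let $\rho\ge1$ and $B,\zeta>0$. Suppose that, with probability at least $1/2$, the optimal decomposition satisfies $\sum\Delta_l\le\rho N$ and $\sum T(\Pi_l)^+\le BN$. Then with probability at least $1-\zeta$, $\mathrm{Box}_v(m,C_\zeta\rho)$ is crossed by a bundle of cost at most $4B$. The constant $C_\zeta$ depends only on $\zeta$.*

*Proof.* On the given event, at least $N/2$ indices have $\Delta_l\le4\rho$ and $T(\Pi_l)\le4B$. Let $A_l$ be the set of values $q(x)$, where $x$ lies on level $lm$ and starts a bundle of duration $m$ and cost at most $4B$ on which $|q-q(x)|\le4\rho$.

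Let $p$ be the probability that $\mathrm{Box}_v(m,8\rho)$ is crossed at cost at most $4B$. An interval of length $4\rho$ contains the $q$-value of a vertex on level $lm$, so it meets $A_l$ with probability at most $p$. Lemma 2.1, applied to $u_l=q(z_l)$, gives $N/4\le CN(p+\sqrt p)$. So $p$ is at least an absolute constant. Now place enough disjoint translates of the box side by side. ∎

### Defects

We use a discounted substitute for the stationary cocycles of [7]. Fix a support and $\eta>0$, and set
$$U(x)=\beta^{-1}\log\sum_z e^{-\beta[T(x,z)+\eta t(z-x)]}.$$
The sum is over all $z$ reachable from $x$, including $x$. For $\beta=\infty$, let $U(x)=\sup_z[-T(x,z)-\eta t(z-x)]$. By (1.1), $0\le U<\infty$ a.s.

The *defect* of a path $\pi$ from $x$ to $z$ is

$$H(\pi)=T(\pi)+\eta t(z-x)+U(x)-U(z). \tag{2.4}$$

It is additive, and it is nonnegative on each step. For $\beta<\infty$, splitting the sum defining $U(x)$ by the first step shows that the two numbers $e^{-\beta H}$ for the steps out of $x$ have sum less than 1. They are the transition probabilities of a killed Markov chain, which we call *the chain*.

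For a set $\Pi$ of paths with common starting vertex and duration, put
$$H(\Pi)=-\beta^{-1}\log\sum_{\pi\in\Pi}e^{-\beta H(\pi)},$$
or $H(\Pi)=\min_\pi H(\pi)$ if $\beta=\infty$. Then $H(\Pi)\ge0$, and (2.4) holds for bundles. Write $H(x,z)$ for the defect of the bundle of all paths from $x$ to $z$.

For a family $\mathcal F$ of paths between two levels, let $H_*(\mathcal F)$ be the minimum over $x$ of $H(\{\pi\in\mathcal F:\pi\text{ starts at }x\})$. Suppose that the restrictions of every path of $\Pi$ to certain non-overlapping time intervals belong to families $\mathcal F_1,\dots,\mathcal F_k$. Then

$$H(\Pi)\ge\sum_iH_*(\mathcal F_i). \tag{2.5}$$

This is the Markov property if $\beta<\infty$, and it is immediate if $\beta=\infty$.

Call a random vertex $Z$ *fresh* if it takes finitely many values and $(\omega_{Z+x})_{t(x)\ge0}$ is i.i.d. with the original law. Auxiliary randomness is allowed. Deterministic vertices are fresh.

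**Lemma 2.4.** *If $\Pi$ is a random bundle from $0$ to a fresh vertex $Z$, then $\mathbb EH(\Pi)=\mathbb ET(\Pi)+\eta\,\mathbb Et(Z)$. In particular, $\mathbb ET(0,Z)\ge0$ for every support.*

*Proof.* The variables $U(0)$ and $U(Z)$ have the same law, so $U(0)\wedge k-U(Z)\wedge k$ has mean zero. As $k\to\infty$, its positive and negative parts increase to those of $U(0)-U(Z)$. This last difference is bounded below by the integrable variable $-T(\Pi)-\eta t(Z)$. It is therefore integrable with mean zero. For the second claim, use $H\ge0$ and let $\eta\to0$. ∎

### Thin bundles fluctuate

This is a perturbation argument of the kind used in [5].

**Lemma 2.5.** *For each $v\in[0,1]\setminus\mathcal P$ there is $c_0\in(0,1)$ with the following property. Let $\Pi$ be a deterministic bundle from $0$ to $(n,y)$, with $|y/n-v|\le c_0$, that uses at most $s\le c_0n$ vertices on each level. Then $\mathbb P(G(\Pi)\in I)\le1-c_0$ for every interval $I$ of length $c_0\sqrt{n/s}$.*

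*Proof.* Let $\mu_x$ be the probability, under the Gibbs measure on $\Pi$, that the path collects $\omega_x$. For $\beta=\infty$ use a maximizing path. Thus $\sum\mu_x=n$. We claim that there are $M_0<M$ and $c_1\in(0,1)$ such that

$$\mathbb E\sum_x\mu_x\mathbf 1\{\omega_x\le M_0\}\ge c_1n. \tag{2.6}$$

Suppose first that $\gamma(v)<M$, and take $M_0=\gamma(v)+2\varepsilon<M$. For small $c_0$ we have $\mathbb E\sum\mu_x\omega_x\le g(n,y)\le(M_0-\varepsilon)n$. Moreover,
$$M_0-\omega_x\le(|M_0|+Q)\mathbf 1\{\omega_x\le M_0\}+(|\omega_x|-Q)^+.$$
So (2.2) with a large $Q$ gives (2.6).

Otherwise $\beta$ and $M$ are both finite. Choose $M_0<M$ and $Q$ with $\mathbb P(-Q\le\omega_0\le M_0)>0$. Given the other weights, $\mu_x$ is increasing in $\omega_x$. For $\omega_x\ge-Q$ it is at least $e^{-\beta(M+Q)}$ times its value at $\omega_x=M$. Hence $\mathbb E[\mu_x;\omega_x\le M_0]\ge c_1\mathbb E\mu_x$, and (2.6) follows.

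Put $c_2=c_1/8$ and $p=c_2/\sqrt{sn}$. Independently with probability $p$, replace each of the at most $sn$ relevant weights by its maximum with an independent copy. Each new weight has density in $[1-p,1+p]$ relative to the old law. The total variation distance between the two environments is therefore at most $\frac12\sqrt{(1+p^2)^{sn}-1}\le c_2$.

Choose $\varepsilon'>0$ with $M_0+\varepsilon'<M$. By convexity of $G$ in the weights, the new value $G'$ satisfies
$$G'-G\ge\varepsilon'\sum_x\mu_x\mathbf 1\{\omega_x\le M_0\}B_x,$$
where the $B_x$ are independent of $\omega$ and i.i.d. Bernoulli with mean $p\,\mathbb P(\omega_0>M_0+\varepsilon')$. By (2.6), with probability at least $c_1/2$ the conditional mean of the sum is at least $c\sqrt{n/s}$. Its conditional variance is at most its conditional mean. When $n/s$ is large, Chebyshev's inequality gives
$$\mathbb P\big(G'-G\ge c_3\sqrt{n/s}\big)\ge c_1/4.$$
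If $\mathbb P(G\in I)>1-c_0$, then $G$ and $G'$ both lie in $I$ with probability at least $1-2c_0-c_2$. This is impossible when $c_0<\min(c_3,c_1/16)$. ∎

## 3. Strict concavity

Suppose (a) fails. Then there is a maximal interval $[a,b]$, $a<b$, on which $\gamma$ is affine and which has an endpoint outside $\mathcal P$. By symmetry we may assume $b\notin\mathcal P$. Let $c_0$ be given by Lemma 2.5 for $v=b$. Costs refer to the support $\ell$ that agrees with $g$ in the directions $[a,b]$.

Put $v_0=(a+b)/2$ and $K=\lceil16/(b-a)\rceil$, and define
$$\mathcal C=\{(t,y):0\le y\le t,\ |y-v_0t|\le(b-a)t/4+1\}.$$
This set contains every $\langle t,v_0\rangle$. It also contains every vertex with $t\ge Kw$ and $|y-v_0t|\le4w$, for any $w\ge1$. A *link* is the bundle of all paths from $x$ to $z$, where $z-x\in\mathcal C$.

Define
$$D(n)=1+\beta^{-1}\log n+\max_{z\in\mathcal C,\ t(z)\le n}\mathbb ET(0,z),\qquad \Phi(n)=\sup_{i\in\mathbb Z_+}2^{-\theta i}D(2^in).$$
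Both functions are nondecreasing. By Lemma 2.2, $D(n)\le\Phi(n)\le Cn^{\theta_0}$. Also $\Phi(2n)\le2^\theta\Phi(n)$, so $\Phi(kn)\le2k^\theta\Phi(n)$ for $k\ge1$.

### 3.1. Costs of links, and large gains

**Lemma 3.1.** *A deterministic link of duration at most $n$ has $\mathbb E|T|\le C\Phi(n)$.*

*Proof.* Let its displacement be $z=(t,y)$. We may assume $t$ is large. Choose $z'=(t,y')\in\mathcal C$ with $|y-y'|\ge(b-a)t/8$.

Let $X_1$ be the total cost of $K$ links of displacement $z$ followed by $K$ links of displacement $z'$, starting at 0. Let $X_2$ be the cost in the opposite order. Both dominate $T(0,Kz+Kz')$, which has nonnegative mean. So
$$\mathbb E|X_1-X_2|=\mathbb E[X_1+X_2-2\min(X_1,X_2)]\le4KD(n).$$
The two links in the slab $[Kt,(K+1)t)$ start more than $t$ apart. Hence $T(Kz',Kz'+z)$ is independent of all the other terms of $X_1-X_2$. For independent $X,Y$, Jensen's inequality gives $\mathbb E|X-\mathbb EX|\le2\mathbb E|X+Y|$. The lemma follows. ∎

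**Lemma 3.2.** *Let $R_L$ be the maximum of $T((0,y),z)^-$ over $0\le y\le L$ and $t(z)=L$. Then*
$$\mathbb P(R_L>u)\le C(\Phi(L)/u)^{2/\theta}.$$
*Consequently, with the maximum taken over paths from $0$,*

$$\mathbb E\max_\pi\sum_{l<N}T(\pi_{lL},\pi_{(l+1)L})^-\le CN\Phi(L). \tag{3.1}$$

*Proof.* Assume $p=\mathbb P(R_L>u)>0$ and let $k=\lceil p^{-1/2}\rceil$, so that $1\le k^2p\le4$. Translate the event $\{R_L>u\}$ by the vectors
$$\langle KkL+iL,v_0\rangle+(0,3Li'),\qquad0\le i,i'<k.$$
These $k^2$ events are independent, and all their possible starting vertices lie in $\mathcal C$.

Inspect the $k$ slabs in increasing order. In the first slab where an event occurs, choose a witnessing pair $x,Z$ with $T(x,Z)<-u$. If no event occurs, put $Z=\langle(K+1)kL,v_0\rangle$. Then $Z$ is fresh.

Each slab contains a success with probability at most $kp$. The vertex $x$ selected in that slab is independent of the weights below it. So each slab contributes at most $Ckp\,\Phi(kL)$ to the expected cost of the link from 0 to $x$. Lemmas 2.4 and 3.1 give
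$$0\le\mathbb ET(0,Z)\le-(1-e^{-1})u+C(k^2p+1)\Phi(kL).$$
Hence $u\le Cp^{-\theta/2}\Phi(L)$, which is the tail bound.

For (3.1), apply Lemma 2.1 with $\rho=V=L$, letting $A_l$ be the set of positions on level $lL$ from which the next slab can be crossed at cost below $-u$. Then integrate over $u$, using $1/\theta>1$. ∎

### 3.2. A speed limit

The function $\kappa(v)=\ell(1,v)-\gamma(v)$ is nonnegative and vanishes exactly on $[a,b]$. For $h>0$ put
$$\sigma^+(h)=\max_{v\in[0,1]}\big(v-\kappa(v)/h\big),\qquad\sigma^-(h)=\min_{v\in[0,1]}\big(v+\kappa(v)/h\big).$$
These lie in $[0,1]$. As $h\downarrow0$, we have $\sigma^+(h)\downarrow b$ and $\sigma^-(h)\uparrow a$. By definition, $\ell+h(\sigma^+(h)t-y)$ is a support.

**Lemma 3.3.** *Let $q=\sigma^+(h)t-y$, let $k,L\ge1$ be integers, and let $B,u>0$. Let $A$ be the event that some path from $0$ satisfies*
$$\sum_{i=1}^kT(\pi_{(i-1)L},\pi_{iL})^+\le B\qquad\text{and}\qquad q(\pi_{kL})\le-u.$$
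*If $\mathbb P(A)>0$, then*
$$u\le\frac{B+Ck\Phi(L)}h+KL\sqrt{k\log(1/\mathbb P(A))}.$$

*Proof.* Sample the weights $S=(S_1,\dots,S_k)$ of the first $k$ slabs of height $L$ from $\mathbb P(\cdot\mid A)$. Let $\pi$ be a witnessing path, chosen as a function of $S$.

*Coupling.* We use Marton's sequential coupling [15]. Let $\nu$ be the unconditioned law of a slab. Let $f_i$ be the conditional density of $S_i$ given $S_1,\dots,S_{i-1}$, relative to $\nu$, and put $p_i=\int(1-f_i)^+d\nu$.

Given $S$, do the following independently for each $i$. With probability $\min(1,1/f_i(S_i))$, set $S_i'=S_i$. Otherwise declare a *mismatch* and sample $S_i'$ with density $(1-f_i)^+/p_i$.

Condition on all the variables with index less than $i$. Then a mismatch has probability $p_i$, and $S_i'$ has density $\min(f_i,1)+(1-f_i)^+=1$. Let $J_i$ count the mismatches up to index $i$. Pinsker's inequality and the chain rule for relative entropy give $\sum\mathbb Ep_i^2\le\log(1/\mathbb P(A))$. Therefore

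$$\mathbb EJ_k\le\sqrt{k\log(1/\mathbb P(A))}. \tag{3.2}$$

*Insertion.* Let $e=\langle KL,v_0\rangle$. Build a new environment by placing each $S_i'$ at the position of $S_i$ translated by $J_{i-1}e$. After each mismatch this leaves a gap of $KL$ levels. Fill the gaps, and all levels from $kL+J_kKL$ upward, with independent weights.

The position and height of each successive block are determined by the past of the construction. Given that past, the block has the product law. So the new environment is i.i.d., and $Z=\pi_{kL}+J_ke$ is fresh in it. Write $T'$ for its costs.

*Repair.* We travel through the points $\pi_{iL}+J_ie$. The slabs without a mismatch cost at most $B$ in total. At a mismatch, cross $S_i'$ by the link of displacement $\langle L,v_0\rangle$, and then cross the gap to $\pi_{iL}+J_ie$. The second displacement has duration $KL$ and satisfies $|y-v_0KL|\le L+1$, so it also gives a link.

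The weights in the gap are independent of the endpoints, so the second link has expected absolute cost at most $C\Phi(L)$. Given $S$ and a mismatch at $i$, the density of $S_i'$ is at most $1/p_i$. So the first link has conditional expected absolute cost at most $C\Phi(L)/p_i$. Since $\mathbb E[p_i^{-1};\text{mismatch at }i]\le1$, we obtain
$$\mathbb ET'(0,Z)\le B+Ck\Phi(L).$$

Finally, $q(Z)\le-u+KLJ_k$. Lemma 2.4 for the support $\ell+hq$ gives $\mathbb ET'(0,Z)+h\,\mathbb Eq(Z)\ge0$. Together with (3.2), this proves the lemma. ∎

### 3.3. Thin bundles of small cost

In this subsection and the next, $j$ is large and $n=2^j$. Put
$$h_j=\frac{\Phi(n)}n,\qquad\sigma_j^\pm=\sigma^\pm(j^{14}h_j),\qquad\delta_j=j^{-2}+\sum_\pm|\sigma_j^\pm-\sigma^\pm(h_j)|.$$
Since $j^{14}h_j\to0$, we have $\sigma_j^+\to b$, $\sigma_j^-\to a$ and $\delta_j\to0$. Define
$$q^+=\sigma_j^+t-y,\qquad q^-=y-\sigma_j^-t.$$
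The next two propositions hold for both signs. We prove them for $+$, writing $q=q^+$ and $\Phi=\Phi(n)$.

**Proposition 3.4.** *Let $m$ be a power of two with $n/j^3\le m\le n$. With probability at least $1-c_0/4$, $\mathrm{Box}_{\sigma_j^\pm}(m,C\delta_jm)$ is crossed by a bundle of cost at most $C\Phi(n)$.*

*Proof.* Let $\varepsilon=j^{-2}$ and let $k$ be the power of two in $[j^6,2j^6)$. Put $L=m/k$ and $B=k\Phi/\varepsilon$. The *fine cost* of a path of duration $m$ is the sum of $T(\pi_{iL},\pi_{(i+1)L})^+$ over its $k$ pieces of duration $L$.

Call a vertex on a level in $m\mathbb Z$ *fast* if it starts a path of duration $m$ and fine cost at most $B$ such that $q(\pi_{i'L})\le q(\pi_{iL})-2\varepsilon m$ for some $i<i'$.

For $h=j^{14}h_j$ we have $(B+Ck\Phi)/h\le4n/j^6\le\varepsilon m$. By Lemma 3.3, for given $i$, $i'$ and $\pi_{iL}$, such a drop has probability at most $e^{-\varepsilon^2k/K^2}\le e^{-cj^2}$. So an interval of length $m$ contains a fast vertex with probability at most $Cmk^2e^{-cj^2}\le\varepsilon^2$.

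Let $v$ attain the maximum defining $\sigma^+(h_j)$. Then $v\ge\sigma^+(h_j)$ and $\kappa(v)\le h_j$. Take $z=\langle Nm,v\rangle$ with $N$ so large that
$$\mathbb ET(0,z)\le2N\Phi,\qquad q(z)\le\delta_jmN.$$
Consider the optimal decomposition for $z$, with slope $\sigma_j^+$. By (2.3), by (3.1) at scale $m$, and because $\beta^{-1}\log n\le\Phi$,

$$\mathbb E\sum_lT(\Pi_l)^+\le CN\Phi. \tag{3.3}$$

Split this class further according to the vertices on the levels $iL$. By (2.1), it contains a path $\pi$ with
$$\sum_{i<kN}T(\pi_{iL},\pi_{(i+1)L})\le T(0,z)+CkN\Phi.$$
By (3.1) at scale $L$, the fine costs of the $N$ segments of $\pi$ have expected sum at most $CkN\Phi$. So the expected number of segments with fine cost above $B$ is at most $C\varepsilon N$. By Lemma 2.1 with $\rho=V=m$, the expected number of segments that start at a fast vertex is also at most $C\varepsilon N$.

Let $d_l$ be the maximum of $q(\pi_t)-q(\pi_{t'})$ over $t\le t'$ in segment $l$. Always $d_l\le m$. Outside the two exceptional kinds of segment, $d_l\le2\varepsilon m+2L\le3\varepsilon m$. Hence $\mathbb E\sum d_l\le C\varepsilon mN$.

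On segment $l$, the value of $q$ lies between $q(z_l)-d_l$ and $q(z_{l+1})+d_l$. Thus $\Delta_l\le q(z_{l+1})-q(z_l)+2d_l$, and

$$\mathbb E\sum_l\Delta_l\le q(z)+C\varepsilon mN\le C\delta_jmN. \tag{3.4}$$

Now apply Markov's inequality to (3.3) and (3.4), and use Lemma 2.3. ∎

We next remove the failure probability at the price of a constant factor.

**Proposition 3.5.** *There is a random bundle $\Pi$ from $0$ to a fresh vertex, of duration at least $n$, such that $\mathbb ET(\Pi)\le C\Phi(n)$ and all its paths satisfy $|q^\pm|\le C\delta_jn$ up to level $n$.*

*Proof.* We build $\Pi$ from a sequence of *attempts* with nonincreasing scales $m$.

*One attempt.* Let $w=\lceil C\delta_jm\rceil$, with $C$ as in Proposition 3.4. Put $d=Kw$ and $e=\langle d,v_0\rangle$, so that $q(e)\ge8w$. From the current vertex $x$:

1. Inspect the weights in $x+e+\mathrm{Box}_{\sigma_j^+}(m,w)$, except those on its top level.
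2. If the box has a crossing as in Proposition 3.4, the attempt is a *success*. Take the link from $x$ to the start of the crossing, and follow the crossing. Otherwise the attempt is a *failure*, and we stay at $x$.
3. In either case, take $K$ links of displacement $e$, arriving at the new current vertex $x'$.

All vertices involved satisfy $q(x)-d\le q\le q(x)+C\delta_jm$. The inspected box lies in $\{q<q(x')-d\}$, because $(K-1)q(e)-w>d$. Hence each attempt avoids all earlier boxes.

The choices made so far depend only on those boxes. Conditionally on them, an attempt succeeds with probability at least $3/4$, and its expected cost is at most $C\Phi$. Indeed, on success the links lie in slabs disjoint from that of the box, so Lemma 3.1 applies. On failure the links have predetermined endpoints, and we use $\mathbb E[|T|;\text{failure}]\le\mathbb E|T|$.

*Stages.* For $s=0,1,\dots,\lceil\log_2j\rceil$, stage $s$ consists of attempts at scale $4^{-s}n$. If the stage accumulates $4^s$ successes, the construction ends. If before that its failures exceed its successes by $2^s$, we abandon it and begin the next stage. If the last stage is abandoned, we finish with the path $x+\langle i,\sigma_j^+\rangle$, $0\le i\le n$, which avoids all inspected boxes.

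*Cost.* Stage $s$ has at most $3\cdot4^s$ attempts. By the gambler's ruin estimate, it is abandoned with conditional probability at most $3^{-2^s}$. The expected total number of attempts is therefore bounded by a constant. The final path is needed with probability at most $3^{-j}\le1/n$, and its conditional expected cost is at most $Cn$. So $\mathbb ET(\Pi)\le C\Phi$.

*Freshness.* A box ends at most $n$ levels above the end of its attempt. A completed stage, or the final path, advances by at least $n$ levels. Within a completed stage, the last box is the highest, and it is crossed. So all inspected weights lie below the endpoint, which is therefore fresh.

*Width.* Among the attempts begun below level $n$, the scales of the successes sum to at most $2n$. The scales of the failures sum to at most $2n+\sum_s2^s4^{-s}n\le4n$. Hence $|q|\le C\delta_jn$ up to level $n$. ∎

### 3.4. A recursion for $D$

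**Proposition 3.6.** *There is $C_1\ge1$ such that, for large $j$ and every power of two $r$ with $C_1\delta_jn\le r\le n/2$,*
$$D(2r)\le D(r)+C\,\frac rn\,\Phi(n).$$

*Proof.* Note that $r\ge n/j^2$ is large. Put
$$\chi=\frac rn\Phi(n),\qquad w=\frac{(b-a)^2r}{100},\qquad\tau=\Big\lceil\frac{4w}{b-a}\Big\rceil.$$
A *$\pm$ lane* is a box $\{0\le t\le2r,\ |q^\pm-iw|\le w/4\}$ with $i\in\mathbb Z$ and $|i|w\le3r$. The number of lanes is bounded by a constant. For each lane, let $\Lambda$ be the set of paths that cross it from the starting vertex attaining $H_*$.

*Step 1: lanes have small defect.* For small $\eta$, Lemma 2.4 gives $\mathbb EH(\Pi)\le C\Phi(n)$ for the bundle of Proposition 3.5. If $C_1$ is large, its paths pass through $n/(2r)$ consecutive deterministic lattice translates of $\mathrm{Box}_{\sigma_j^\pm}(2r,w/8)$. By (2.5) and stationarity, the family of paths crossing one such box has $\mathbb EH_*\le C\chi$. Every lane contains such a translate, so

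$$\mathbb EH(\Lambda)\le C\chi. \tag{3.5}$$

This also implies

$$\beta^{-1}\le C\chi. \tag{3.6}$$

To see this, let $\beta<\infty$, and let $\Lambda,\Lambda'$ belong to the $+$ and $-$ lanes with $i=1$. These lanes are disjoint on level 0, and disjoint in the opposite order on level $2r$. Run independent chains from their two starting vertices. If the chains follow $\Lambda$ and $\Lambda'$, they meet. Exchanging tails at the first meeting preserves the law and maps this event to a disjoint one. So its probability is at most $1/2$. That is, $H(\Lambda)+H(\Lambda')\ge\beta^{-1}\log2$, and (3.6) follows from (3.5).

*Step 2: the two ends.* Fix $x\in\mathcal C$ with $r<t(x)\le2r$. Let $\Lambda_0$ be the set of all paths of duration $\tau$ from 0. Let $\Lambda_x$ be the set of all paths to $x$ from the vertex on level $t(x)-\tau$ that minimizes $H(\cdot,x)$. Apply (2.5) to the two halves of the link from 0 to $x'=\langle2\tau,v_0\rangle$. By stationarity and Lemma 2.4,

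$$\mathbb EH(\Lambda_0)+\mathbb EH(\Lambda_x)\le\mathbb ET(0,x')+2\tau\eta. \tag{3.7}$$

*Step 3: routing.* Choose arbitrarily one path from $\Lambda_0$, one from $\Lambda_x$, and one from each lane. We claim that one can travel from 0 to $x$ by following at most six of them in succession.

We have $q^++q^-=(\sigma_j^+-\sigma_j^-)t$ and $\sigma_j^+-\sigma_j^-\ge b-a$. So in $\tau$ steps a path increases $q^+$ or $q^-$ by at least $2w$. It therefore passes from one side of a lane to the other, and meets the path chosen in that lane. If it stays in a lane of one sign during these steps, it meets a lane path of the other sign. All the points to which we apply this have $|q^\pm|\le3r$.

Thus from 0 we can reach a point $z_1$ of a $+$ lane path $P$, with $t(z_1)\le2\tau$. Working backward, we can reach $x$ from a point $z_2$ of a $-$ lane path $P'$, with $t(z_2)\ge t(x)-2\tau$. For both signs,
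$$q^\pm(z_2)-q^\pm(z_1)\ge(b-a)r/4-1-4\tau\ge w.$$
Comparing values of $q^-$ shows that $P'$ has larger $y$ than $P$ on level $t(z_1)$. Comparing values of $q^+$ shows the opposite order on level $t(z_2)$. So $P$ and $P'$ meet in between, which proves the claim.

*Step 4: adding defects.* We deduce that

$$H(0,x)\le H(\Lambda_0)+H(\Lambda_x)+\sum_{\text{lanes}}H(\Lambda)+C\beta^{-1}. \tag{3.8}$$

For $\beta=\infty$, choose minimizing paths and use the nonnegativity of defects.

For $\beta<\infty$, run an independent chain from the starting vertex of each of these sets. An *itinerary* is a list of at most six of the chains, beginning with that of $\Lambda_0$. For a fixed itinerary, follow each chain until the first time it meets the next one on the list. This rule does not look ahead, so the resulting path is a copy of the chain started at 0. It hits $x$ with probability $e^{-\beta H(0,x)}$.

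If every chain follows its own set, then by Step 3 some itinerary hits $x$, since switching at the earliest opportunity preserves all later opportunities. There are boundedly many itineraries, so a union bound gives (3.8).

Take expectations in (3.8), use (3.5)–(3.7) and Lemma 2.4, and let $\eta\to0$. This gives $\mathbb ET(0,x)\le\mathbb ET(0,x')+C\chi$, where $t(x')\le r$. The increase of the term $\beta^{-1}\log n$ in $D$ is also at most $C\chi$, by (3.6). ∎

### 3.5. Proof of part (a)

Write $D_j=D(2^j)$ and $\Phi_j=\Phi(2^j)=\max(D_j,2^{-\theta}\Phi_{j+1})$. Proposition 3.6 says that, for large $i$,

$$D_{i+1}\le D_i+C2^{-s}\Phi_{i+s}\qquad\text{whenever }s\ge1\text{ and }C_1\delta_{i+s}\le2^{-s}. \tag{3.9}$$

*The $\delta_j$ are almost summable.* We have $h_{j+1}\le2^{\theta-1}h_j$. By monotonicity of $\sigma^\pm$, the numbers $\mu_i=\sum_\pm|\sigma^\pm(h_{i-1})-\sigma^\pm(h_i)|$ are summable. Also $j^{14}h_j\le h_i$ when $i\le j-C\log j$. Put $\bar\delta_j=\max\{\delta_i:j\le i\le j+4\log_2j\}$. For large $j$,
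$$j^{-2}\le\bar\delta_j\le j^{-2}+\sum_{|i-j|\le C\log j}\mu_i.$$
Since $\sum\mu_i<\infty$, it follows that

$$\sum_{j\le J}\bar\delta_j\le C+C\sum_{i\le2J}\mu_i\log(i+1)=o(\log J). \tag{3.10}$$

*Eventually $\Phi_j=D_j$.* The supremum defining $\Phi$ is attained, because $D(n)=o(n^\theta)$. So $\Phi_i=D_i$ for infinitely many $i$. Using (3.9) with a large fixed $s$, for all large $i$ we get
$$D_{i+1}-D_i\le C2^{-(1-\theta)s}\Phi_{i+1}\le(1-2^{-\theta})\Phi_{i+1}.$$
Thus $\Phi_{i+1}=D_{i+1}$ implies $D_i\ge2^{-\theta}\Phi_{i+1}$, that is, $\Phi_i=D_i$. Backward induction proves the claim.

*Upper bound.* For large $j$, let $s$ be the largest integer with $C_1\bar\delta_j\le2^{-s}$. Then $1\le s\le2\log_2j$, and (3.9) applies for $j\le i\le j+s$. It gives $D_{i+1}\le(1+C2^{-(1-\theta)s})D_i$. Since $s2^{-(1-\theta)s}$ is bounded, $D_{j+s}\le CD_j$. Using (3.9) once more, with $i=j$, we obtain
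$$D_{j+1}\le(1+C\bar\delta_j)D_j.$$
By (3.10),

$$\Phi_j=D_j=j^{o(1)}. \tag{3.11}$$

*Lower bound.* Let $n=2^j$ and let $e$ be as in an attempt at scale $n$. Let $\Pi$ be the deterministic bundle of all paths from 0 to $2e+\langle n,\sigma_j^+\rangle$ with $|q^+|\le C\delta_jn$, where $C$ is large.

Take a crossing as in Proposition 3.4 of the box translated by $e$, and attach a link at each end. By Lemma 3.1 and Markov's inequality, $T(\Pi)\le C\Phi_j$ with probability at least $1-c_0/2$. By Lemma 3.2, $T(\Pi)\ge-C\Phi_j$ with probability at least $1-c_0/4$.

The direction of the endpoint tends to $b$, and $\delta_j\to0$. So Lemma 2.5 forces $\Phi_j\ge c\delta_j^{-1/2}$ for all large $j$. By (3.11), $\delta_j\ge j^{-o(1)}$. This contradicts (3.10). ∎

## 4. Differentiability

Suppose that $\lambda=\frac12\big(\gamma'(\xi-)-\gamma'(\xi+)\big)>0$ for some $\xi\in(0,1)$. In this section $q=y-\xi t$. Let $T_\pm$ be the costs for the supports $\gamma(\xi)t+\gamma'(\xi\pm)q$, and let $T$ be the cost for their average. For a bundle from $x$ to $z$,

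$$T=T_\pm\pm\lambda q(z-x)=\lambda|q(z-x)|+\min(T_+,T_-). \tag{4.1}$$

The *gain* of a bundle is $\max(T_+^-,T_-^-)$. A superscript $W$, as in $T^W(x,z)$, restricts to paths with $|q-q(x)|\le W$; the cost is $+\infty$ if there are none. We prove estimates for the sign $+$. The other sign is symmetric.

**Drift bundles.** For every $\varepsilon>0$ there is an integer $K$ such that the following holds for all large integers $W$. Each vertex $z$ with $t(z)=KW$ and $0\le q(z)\le9W$ is joined to 0 by a deterministic bundle satisfying

$$-2W\le q\le10W,\qquad\mathbb E|T_+|\le\varepsilon W. \tag{4.2}$$

Indeed, let $v=y(z)/t(z)\in[\xi,\xi+9/K]$, and take all paths through the points $\langle iW,v\rangle$, $0\le i\le K$. By the definition of $\gamma'(\xi+)$ and Lemma 2.2, each of the $K$ pieces has $\mathbb E|T_+|\le W\,o(1/K)+CW^{\theta_0}$. Choose $K$ large and then $W$ large.

**Lemma 4.1.** *For every $\varepsilon>0$, $\ \mathbb P\big(\inf_zT_\pm^W(0,z)<-\varepsilon W\big)\to0$ as $W\to\infty$.*

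*Proof.* Fix $N$, and let $p$ be the probability of this event with the restriction $t(z)\le N$. Take drift bundles with parameter $\varepsilon'$.

From the current vertex $x$, inspect the strip $|q-q(x)|\le W$ level by level, for at most $N$ levels. Stop as soon as some $z$ has $T_+^W(x,z)<-\varepsilon W$, and move to $z$. If there is none, put $z=x$. Then follow a drift bundle from $z$ to a vertex $x'$ with $5W\le q(x'-x)<5W+1$. Repeat from $x'$.

The next round uses only weights with $t\ge t(x')$ and $q\ge q(x')-3W$. None of these has been used, so the rounds are i.i.d. On success the drift bundle uses uninspected weights, and on failure its endpoints are predetermined. So the expected $T_+$-cost of a round is at most $-\varepsilon Wp+2\varepsilon'W$.

Rounds have bounded duration. By the law of large numbers and (1.1), this expected cost is nonnegative. Hence $p\le2\varepsilon'/\varepsilon$ for large $W$, uniformly in $N$. ∎

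Let $c_0$ be given by Lemma 2.5 for $v=\xi$, or let $c_0=1/2$ if $\xi\in\mathcal P$. Let $S(n)$ be the least integer $s\ge1$ such that

$$\mathbb P\big(T^s(0,\langle m,\xi\rangle)\le s\big)\ge1-c_0/2\qquad\text{for all }0\le m\le n. \tag{4.3}$$

Then $S$ is nondecreasing, and (4.3) holds for every real $s\ge S(n)$.

**Lemma 4.2.** *We have $S(n)\le Cn^{\theta_0}$, $S(n)\to\infty$, and $\beta^{-1}\log n=o(S(n))$.*

*Proof.* Let $z=\langle m,\xi\rangle$ with $m\le n$. By Lemma 2.2 and its time reversal, with probability at least $1-c_0/2$, both $G(0,x)$ and $G(x,z)$ are within $Cn^{\theta_0}$ of their $g$-values for every intermediate vertex $x$. On this event $T(0,z)\le Cn^{\theta_0}$. By (4.1), the bundle of paths through any $x$ with $|q(x)|>s$ then costs at least $\lambda s-Cn^{\theta_0}$.

The bundle of all paths is the union of these $O(n^2)$ bundles and the confined one. If $s$ is a large multiple of $n^{\theta_0}$, the bundle supplied by (2.1) must be the confined one, and its cost is at most $s$. This proves the upper bound.

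Suppose $\xi\notin\mathcal P$, $n$ is large, and $S(n)\le s:=\lceil n^{1/4}\rceil$. By (4.3) and Lemma 4.1, $|T^s(0,\langle n,\xi\rangle)|\le s$ with probability greater than $1-c_0$. This contradicts Lemma 2.5, since $s=o(\sqrt{n/s})$. So $S(n)>n^{1/4}$ for large $n$.

If $\xi\in\mathcal P$, then $\beta^{-1}=0$. For fixed $s$,
$$T^s(0,\langle n,\xi\rangle)\ge\sum_{t<n}\ \min_{|y-\xi t|\le s}(M-\omega_{(t,y)})-C\to\infty\quad\text{a.s.}$$
So $S(n)\to\infty$ in this case too. ∎

Since $S(n)=o(n^\theta)$, there are arbitrarily large $n$ such that

$$S(n')\le S(n)(n'/n)^\theta\qquad\text{for all }n'\ge n. \tag{4.4}$$

From now on $n$ is such an integer. Put $s=S(n)$ and $\rho_i=2^is$ for $i\ge0$. Let $R_i$ be the largest gain of a bundle in $\mathrm{Box}_\xi(n,2\rho_i)$ that starts on level 0 and ends anywhere.

**Lemma 4.3.** *Fix $\varepsilon\in(0,1)$. If $n$ is large, then for all $i\ge0$ and $u\ge\varepsilon\rho_i$,*
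$$\mathbb P(R_i>u)\le C\varepsilon\,\frac{\rho_i}u\Big(\frac su\Big)^{1/\theta}.$$
*The constant $C$ does not depend on $\varepsilon$.*

*Proof.* It suffices to bound the probability $p$ that such a bundle has $T_+<-u$. Put
$$W=\lceil u/\varepsilon\rceil\ge\rho_i,\qquad k=\max\big\{1,\lfloor(u/4s)^{1/\theta}\rfloor\big\}.$$
By (4.4), $S((k-1)n)\le u/4$. Take $K$ so that (4.2) holds with $\varepsilon/16$ in place of $\varepsilon$. Then drift bundles have $\mathbb E|T_+|\le u/8$.

In each of the $k$ slabs of height $n$ starting at levels $KW+ln$, $0\le l<k$, place at least $cW/\rho_i$ disjoint translates of the box inside $\{W\le q\le8W\}$. Suppose the total number of boxes is at least $1/p$. Then with probability at least $1/2$, one of them contains a bundle starting on its lowest level with $T_+<-u$.

Choose such a bundle in the *highest* possible slab $l$, and let $x$ be its starting vertex. This choice is independent of the weights below $x$. Go from 0 to $x-\langle ln,\xi\rangle$ by a drift bundle, and then to $x$ with deviation at most $u/4$. With conditional probability at least $1/4$, the two $T_+$-costs are at most $u/4$ and $u/4+\lambda$ respectively.

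So with probability at least $1/8$,
$$\inf_zT_+^{11W}(0,z)\le-u/2+\lambda<-\varepsilon W/5.$$
Since $W\ge s$ is large, this contradicts Lemma 4.1. Hence $p\le C\rho_i/(Wk)$, which is the stated bound. ∎

### Proof of part (b)

Fix a small $\eta>0$. We shall show that, for large $n$, (4.3) holds with $C\eta s$ in place of $s$, where $C$ does not depend on $\eta$. For small $\eta$ this contradicts the minimality of $s=S(n)$.

Let $1\le m\le n$. Take the optimal decomposition, with slope $\xi$, of the paths from 0 to $\langle Nm,\xi\rangle$. Let $Y_l$ and $Y_l'$ be the gains of the parts of $\Pi_l$ before and after $x_l$. Put $\Delta=\sum_l\Delta_l$. By (4.1),

$$T(\Pi_l)\ge\lambda\Delta_l-Y_l-Y_l'. \tag{4.5}$$

*Step 1: the gains are small.* Let $i(l)$ be the least $i\ge0$ with $\Delta_l\le\rho_i$. Then $\rho_{i(l)}\le s+2\Delta_l$, so
$$\sum_lY_l\le\eta(Ns+2\Delta)+\sum_{i\ge0}\int_{\eta\rho_i}^\infty\#\{l:i(l)=i,\ Y_l>u\}\,du.$$

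Let $A_l(i,u)$ be the set of values $q(x)$, where $x$ lies on level $lm$ and starts a bundle of duration at most $m$ and gain greater than $u$ on which $|q-q(x)|\le\rho_i$. These sets are independent over $l$. Each meets an interval of length $\rho_i$ with probability at most $\mathbb P(R_i>u)$. Every index counted in the integrand has $q(z_l)\in A_l(i,u)$.

For $k\ge0$, let $X_k$ be the sum of integrals above, with each count replaced by the maximum in Lemma 2.1 for $V=2^ks$. Apply Lemmas 2.1 and 4.3 with $\varepsilon\le\eta$, and substitute $u=sv$. Since $1/\theta>1$,
$$\mathbb EX_k\le CNs\sum_{i\ge0}\int_{\eta2^i}^\infty\Big(\varepsilon2^iv^{-1-1/\theta}+\sqrt{\varepsilon2^k}\,v^{-(1+1/\theta)/2}\Big)dv\le C_\eta\sqrt\varepsilon\,2^{k/2}Ns.$$
So $X=\sum_k2^{-k}X_k/(Ns)$ has $\mathbb EX\le C_\eta\sqrt\varepsilon$.

The sequence $q(z_l)$ has total variation at most $\Delta$. The least $k\ge0$ with $\Delta\le2^kNs$ satisfies $2^kNs\le Ns+2\Delta$. Therefore
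$$\sum_lY_l\le(\eta+X)(Ns+2\Delta).$$
The second part of each $\Pi_l$ ends on the top level of its slab. So the same argument applies to $Y_l'$, using the time reversal of Lemma 4.3.

Choose $\varepsilon$ small in terms of $\eta$. For large $n$, and for all $m\le n$ and all $N$, with probability at least $3/4$ we have

$$\sum_l(Y_l+Y_l')\le3\eta(Ns+2\Delta). \tag{4.6}$$

*Step 2: cheap crossings of narrow boxes.* Take $n$ large and then $N$ large. By (2.3), (1.1) and Lemma 4.2, $\sum T(\Pi_l)\le\eta Ns$ with probability at least $3/4$. Combine this with (4.5) and (4.6). If $\eta\le\lambda/12$, then with probability at least $1/2$,
$$\Delta\le8\eta Ns/\lambda,\qquad\sum_lT(\Pi_l)^+\le C\eta Ns.$$
Let $w=\lceil C\eta s\rceil$ with $C$ large. By Lemma 2.3, for every $m\le n$, $\mathrm{Box}_\xi(m,w)$ is crossed at cost at most $C\eta s$ with probability at least $1-c_0/4$.

*Step 3: fixed endpoints.* Put $d=\lceil(w+2)/\min(\xi,1-\xi)\rceil\le C\eta s$. Suppose $2d<m\le n$, and take a crossing of $\langle d,\xi\rangle+\mathrm{Box}_\xi(m-2d,w)$ as in Step 2. Its first vertex can be reached from 0, and $\langle m,\xi\rangle$ can be reached from its last vertex.

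Make these two connections by single paths that depend only on the endpoints. They lie in other slabs, so their expected absolute cost is at most $Cd$. By Markov's inequality,
$$\mathbb P\big(T^{C\eta s}(0,\langle m,\xi\rangle)\le C\eta s\big)\ge1-c_0/2.$$
For $m\le2d$, a single deterministic path gives the same bound. This is the required contradiction, and the theorem is proved. ∎
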